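\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\JJ}{\mathcal J}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Convex Billiards with Caustics in Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the strictly convex hypersurfaces, in irreducible symmetric spaces of nonconstant curvature, whose billiards have caustics arbitrarily near the boundary. In rank one they are the Hermitian quadrics, that is, the hyperplane sections of the Jordan algebra model. In higher rank there are none. This solves Birkhoff's problem on integrable convex billiards for these spaces. We also classify the strictly convex hypersurfaces whose geodesics have a Joachimsthal integral.
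\end{abstract}

\maketitle

\section{Introduction}
This paper answers two questions about a strictly convex hypersurface $S$ in an irreducible symmetric space:
\begin{itemize}
\item when does the billiard in $S$ have caustics arbitrarily near $S$?
\item when do the geodesics of $S$ have a Joachimsthal integral?
\end{itemize}

\subsection{History of the caustic problem}
A caustic of a billiard is a hypersurface whose tangent rays reflect to tangent rays. Birkhoff's problem, first stated in print by Poritsky \cite{Por}, is to find the convex tables in which a neighborhood of the boundary is foliated by caustics. For the Euclidean plane, a proof that only ellipses occur was announced recently \cite{OAI}. Glutsyuk, Izmestiev and Tabachnikov \cite{GIT} formulated a version of the problem for Riemannian surfaces.

In dimension at least three caustics are scarce. In 1995, Berger \cite{Ber} and Gruber \cite{Gru} proved that in Euclidean space only quadrics have them. Glutsyuk \cite{Glu} extended Berger's theorem to spheres and real hyperbolic spaces, where confocal quadrics had been studied by Veselov \cite{Ves}. Fierobe \cite{Fie} obtained related results for projective and pseudo-Euclidean billiards. These proofs depend on the geodesics being straight lines in a suitable chart. We know of no earlier classification in an irreducible symmetric space of nonconstant curvature, even in $\C P^2$.

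Here we solve Birkhoff's problem in all of these spaces. In place of a foliation we assume only a sequence of caustics approaching the boundary. (See Theorems \ref{main} and \ref{tables}.)

\subsection{History of the Joachimsthal problem}
Joachimsthal observed that along a geodesic of an ellipsoid, the normal curvature is proportional to the cube of the distance from the center to the tangent plane. In Euclidean space, an integral of this kind forces the affine cubic form to vanish. The hypersurface is then a quadric by the theorem of Maschke, Pick and Berwald \cite{NS}. In complex space forms, the special case in which the normal curvature itself is constant along geodesics is well known. It leads to geodesic spheres, horospheres and tubes over totally geodesic complex submanifolds (see \S4 of \cite{NR}).

We treat the general case for strictly convex hypersurfaces, and show that the two questions have the same answer.

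\subsection{Hypersurfaces in Symmetric Spaces: Notation and Definitions}
Throughout, $M$ is a simply connected irreducible Riemannian symmetric space of nonconstant sectional curvature. We write
\begin{gather*}
R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]},\qquad R(X,Y,Z,W)=\ip{R(X,Y)Z}{W},
\end{gather*}
and $J_YX=R(X,Y)Y$ for the Jacobi operator.

Let $S\subset M$ be a smooth connected embedded hypersurface with unit normal $N$. Put $AX=\nabla_XN$ and $h(X,Y)=\ip{AX}{Y}$. We always assume that $S$ is \emph{strictly convex}, meaning that $h$ is positive definite; thus $N$ points outward. The connection $D$ of $S$ satisfies $\nabla_XY=D_XY-h(X,Y)N$. The Codazzi and Gauss equations are
\begin{align*}
(D_Xh)(Y,Z)-(D_Yh)(X,Z)&=R(X,Y,N,Z),\\
R^S(X,Y,Z,W)-R(X,Y,Z,W)&=h(Y,Z)h(X,W)-h(X,Z)h(Y,W).
\end{align*}

\begin{definition}
$S$ has a \emph{Joachimsthal integral} if there is a smooth function $\rho>0$ on $S$ such that $\rho^3h(\dot x,\dot x)$ is constant along every geodesic $x(t)$ of $S$.
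\end{definition}

\subsection{Our approach}
Billiard orbits that graze $S$ follow its geodesics and carry an adiabatic invariant, an idea that goes back to Lazutkin \cite{Laz}. We use this to show that caustics near $S$ produce a Joachimsthal integral. Together with the Codazzi equation, the integral determines all of $Dh$. Differentiating once more gives an algebraic relation between $h$ and $R$.

In rank one, this relation says that $S$ has an osculating Hermitian quadric at each point, and we then show that the quadric does not move. In higher rank, we test the relation on flats tangent to $S$ and reach a contradiction. The facts we use about restricted roots can be found in \cite{Hel}.

\section{Setup and Statement of Results}

\subsection{Hermitian Quadrics in Rank One}\label{model}
Suppose that $M$ has rank one. Then $M$ is $\K P^n$ or $\K H^n$, where $\K$ is $\C$, $\mathbb H$ or $\mathbb O$ and $n\ge2$, with $n=2$ for $\mathbb O$. Let $m=\dim_\R\K$. We scale the metric so that the curvature lies between $c$ and $4c$, where $c=\pm1$. Each nonzero tangent vector $Y$ lies in a unique $\K$-line $L_Y$, of real dimension $m$. If $\Pi_Y$ is the orthogonal projection onto $L_Y$, then
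\begin{equation}\label{jacobi}
J_Y=c\,(|Y|^2I-Y\otimes Y)+3c\,(|Y|^2\Pi_Y-Y\otimes Y).
\end{equation}

We recall the standard matrix model (see \cite{Tai} and \S19 of \cite{Mos}). Let $\JJ$ be the Jordan algebra of matrices
\[
F=\begin{pmatrix}a&c\,b^*\\ b&B\end{pmatrix},\qquad a\in\R,\quad b\in\K^n,\quad B=B^*,
\]
with product $F\circ F'=\frac12(FF'+F'F)$. Then $M$ is the orbit of $o=\diag(1,0,\dots,0)$ under the identity component of $\operatorname{Aut}\JJ$, which acts by isometries. We have $T_oM=\K^n$, and the $\K$-line through $w$ consists of those $w'$ with $w'w'^*\in\R\,ww^*$. The geodesic with unit initial vector $w$ is
\[
E(t)=\begin{pmatrix}\cs^2t&c\cs t\sn t\;w^*\\ \cs t\sn t\;w&c\sn^2t\;ww^*\end{pmatrix},
\]
where $(\cs,\sn)$ is $(\cos,\sin)$ for $c=1$ and $(\cosh,\sinh)$ for $c=-1$.

Each $F\in\JJ$ defines a function $f_F(E)=\tr(F\circ E)$ on $M$.

\begin{definition}
A \emph{Hermitian quadric} is the zero set of $f_F$, for some $F\ne0$.
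\end{definition}

At $o$, the function $f=f_F$ satisfies
\begin{equation}\label{jet}
f=a,\qquad \nabla f=2c\,b,\qquad \Hess f(w,w)=2c\,(\ip{Bw}{w}-a|w|^2),
\end{equation}
where $\ip{Bw}{w}=\operatorname{Re}\tr(B\,ww^*)$.

Call a quadratic form on $T_xM$ \emph{Hermitian} if it is a multiple of the metric on each $\K$-line. At $o$ these are exactly the forms $\ip{Bw}{w}$. Indeed, a Hermitian form has diagonal terms $B_{ii}|w_i|^2$. On the line $w_i=\mu w_j$, its $(i,j)$ cross term must equal $\ell(\mu)|w_j|^2=\ell(w_i\bar w_j)$, with $\ell$ real linear.

By homogeneity, the following hold at every $x\in M$.
\begin{enumerate}
\item[(H1)] The map $F\mapsto(f_F,\nabla f_F,\Hess f_F)|_x$ is a linear isomorphism onto the space of triples consisting of a number, a vector and a Hermitian form.
\item[(H2)] Along unit speed geodesics, $f_F'''=-4c\,f_F'$.
\item[(H3)] If $f_F$ and $\nabla f_F$ vanish at $x$, and $\Hess f_F$ vanishes on a hyperplane of $T_xM$, then $F=0$.
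\end{enumerate}
The last assertion holds because every $\K$-line meets the hyperplane nontrivially. It shows that if $F\neq0$ and $f_F$ vanishes on $S$, then $\nabla f_F$ has no zeros on $S$. It also shows that any open piece of $S$ determines $F$ up to scale.

For small $\lambda$, we define the \emph{confocal family} of $F$ by
\[
F_\lambda=F+c\lambda F^2+(c\lambda)^2F^3+\cdots.
\]
For example, $F=\diag(-1,c/a_1^2,\dots,c/a_n^2)$ gives the ellipsoid whose equation in polar coordinates at $o$ is
\[
\frac{\sn^2t}{\cs^2t}\sum_j\frac{|w_j|^2}{a_j^2}=1 .
\]
It is closed and strictly convex once the $a_j$ are multiplied by a small common factor. Its confocal family is obtained by replacing $a_j^2$ with $(a_j^2-\lambda)/(1+c\lambda)$.

\subsection{Caustics and Joachimsthal Integrals}
Now let $M$ have any rank. A \emph{collar} over an open set $U\subset S$ is a set
\[
V=\{\exp_x(-sN):x\in U,\ 0\le s<s_0\}
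\]
on which $(x,s)$ are coordinates. We call $s$ the \emph{depth}. A \emph{chord} of $V$ is a geodesic segment in $V$ with both ends on $U$. Two chords are \emph{consecutive} if the second is the reflection of the first at its endpoint.

\begin{definition}
A subset $C\subset V$ is a \emph{caustic set} if its depth has a positive lower bound and, of two consecutive chords of $V$, one meets $C$ exactly when the other does.

We say that $S$ \emph{has caustics near} $x\in S$ if some collar containing $x$ has caustic sets $C_j$ that accumulate at $x$, that is, $\inf_j\dist(x,C_j)=0$.
\end{definition}

No regularity or convexity is required of $C$. We check in \S\ref{closed} that the region bounded by a convex caustic in the usual sense gives a caustic set.

\begin{prop}\label{graze}
Suppose that caustic sets $C_j$ in a collar accumulate at $x_0$. Then some neighborhood of $x_0$ in $S$ has a Joachimsthal integral, and the $C_j$ accumulate at each of its points.
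\end{prop}

We prove this in \S\ref{grazeproof}.

\subsection{Main Result}
\begin{theorem}\label{main}
Let $S$ be a connected strictly convex hypersurface in an irreducible symmetric space $M$ of nonconstant curvature. The following are equivalent.
\begin{enumerate}
\item $S$ has caustics near each of its points.
\item Each point of $S$ has a neighborhood with a Joachimsthal integral.
\item $M$ has rank one and $S$ lies in a Hermitian quadric.
\end{enumerate}
In this case, the nearby confocal quadrics on the inner side of $S$ are caustics.
\end{theorem}

Proposition \ref{graze} gives (1)$\Rightarrow$(2). We prove (2)$\Rightarrow$(3) in \S\ref{rankone} and \S\ref{higher}, and (3)$\Rightarrow$(1) in \S\ref{confocal}. For $\K=\C$ and $\mathbb H$, Hermitian quadrics lift under the Hopf fibration to ordinary quadrics, so the last assertion is close to the classical theory \cite{Ves}. Our proof also covers the Cayley planes, which have no such fibration.

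\subsection{Classification of Integrable Tables}
A \emph{table} is a compact domain $\Omega\subset M$, with smooth connected strictly convex boundary, in which every geodesic reaches the boundary. A \emph{convex caustic} of $\Omega$ is the boundary of a compact domain $K$ in the interior of $\Omega$ such that
\begin{itemize}
\item $\partial K$ is smooth and strictly convex;
\item each chord of $\Omega$ meets $K$ in a connected set, possibly empty;
\item chords tangent to $\partial K$ reflect to chords tangent to $\partial K$.
\end{itemize}

\begin{theorem}\label{tables}
For a table $\Omega$ in $M$, exactly one of the following holds.
\begin{enumerate}
\item $M$ has rank one, $\partial\Omega$ lies in a Hermitian quadric, and an inner neighborhood of $\partial\Omega$ is foliated by confocal convex caustics.
\item Some neighborhood of $\partial\Omega$ meets no convex caustic.
\end{enumerate}
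\end{theorem}

Together with \cite{Ber,Gru,Glu}, this settles Birkhoff's problem in all irreducible symmetric spaces of dimension at least three.

\section{Proofs}

\subsection{Structure Equations}
Suppose that $S$ has a Joachimsthal integral, and put $\sigma=d\log\rho$. Then
\begin{equation}\label{joach}
(D_Yh)(Y,Y)=-3\sigma(Y)h(Y,Y).
\end{equation}
Write $p=R(X,Y,Y,N)$. The Codazzi equation gives $(D_Xh)(Y,Y)-(D_Yh)(X,Y)=-p$. Combining this with the polarization of \eqref{joach}, we get
\begin{align}
(D_Xh)(Y,Y)&=-\sigma(X)h(Y,Y)-2\sigma(Y)h(X,Y)-\tfrac23p,\label{dh1}\\
(D_Yh)(X,Y)&=-\sigma(X)h(Y,Y)-2\sigma(Y)h(X,Y)+\tfrac13p.\label{dh2}
\end{align}
Define $Q:T_xS\to T_xM$ by
\[
QY=AY+\sigma(Y)N.
\]

\begin{lemma}\label{key}
At each $x\in S$ there is a symmetric bilinear form $\beta$ on $T_xS$ such that, for all $X,Y\in T_xS$,
\begin{equation}\label{star}
\ip{J_YQY}{X}=h(Y,Y)\beta(X,Y)-h(X,Y)\beta(Y,Y).
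\end{equation}
\end{lemma}

\begin{proof}
Extend $X$ and $Y$ so that $DX=DY=0$ at $x$. Let $\equiv$ denote equality modulo terms $h(Y,Y)\beta_1(X,Y)+h(X,Y)\beta_2(Y,Y)$, where $\beta_1$ and $\beta_2$ are symmetric forms independent of $X$ and $Y$. Note that $D\sigma$ is symmetric.

Since $\nabla R=0$,
\begin{align*}
Y(p)&=R(X,Y,Y,AY)-h(X,Y)R(N,Y,Y,N)-h(Y,Y)R(X,N,Y,N)\\
&\equiv R(X,Y,Y,AY).
\end{align*}
Differentiate \eqref{joach} along $X$ and \eqref{dh1} along $Y$. Using \eqref{joach}--\eqref{dh2} again, we find
\begin{align*}
(D^2_{X,Y}h)(Y,Y)&\equiv 2\sigma(Y)p,\\
(D^2_{Y,X}h)(Y,Y)&\equiv-\tfrac23\sigma(Y)p-\tfrac23R(X,Y,Y,AY).
\end{align*}
By the Ricci identity and the Gauss equation, the difference of the left sides is
\[
-2R^S(X,Y,Y,AY)\equiv-2R(X,Y,Y,AY).
\]
Hence $\frac83R(X,Y,Y,QY)\equiv0$. Setting $X=Y$ shows that $\beta_2=-\beta_1$ in this last relation, which gives \eqref{star}.
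\end{proof}

Let $r(Y)=\beta(Y,Y)/h(Y,Y)$. The right side of \eqref{star} equals $\frac12h(Y,Y)^2\,dr_Y(X)$.

\subsection{Grazing Orbits}\label{grazeproof}
Consider the chord that leaves $x$ with velocity $\cos\theta\,u-\sin\theta\,N$, where $u\in T_xS$ is a unit vector and $\theta>0$ is small. Put $\kappa=h(u,u)$ and $\dot\kappa=(D_uh)(u,u)$. Let $(x',u',\theta')$ describe the next chord. All estimates below are uniform on compact subsets of $U$.

On $S$, the Hessian of $s$ annihilates $N$ and equals $-h$ on $TS$. Differentiating along a geodesic of $S$ gives $\nabla^3s(u,u,u)=-\dot\kappa$. So for $t=O(\theta)$, the depth along the chord is
\[
s(t)=t\sin\theta-\tfrac12\kappa t^2-\tfrac16\dot\kappa t^3+O(\theta^4),
\]
and this may be differentiated with error $O(\theta^3)$. Thus the chord has length $l=2\theta/\kappa+O(\theta^2)$ and maximal depth
\[
\delta=\frac{\theta^2}{2\kappa}\,(1+O(\theta)).
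\]
From $s(l)=0$ and $\sin\theta'=-\dot s(l)$ we obtain $\sin\theta'-\sin\theta=\frac16\dot\kappa l^2+O(\theta^3)$. Therefore
\[
\frac{\theta'}{\theta}=1+\frac{\dot\kappa\,l}{3\kappa}+O(\theta^2).
\]

In the coordinates $(x,s)$ the metric has the form $ds^2+g_s$, and both $s$ and $\dot s$ are $O(\theta)$ on the chord. Hence the projection of the chord to $S$ has speed $1+O(\theta^2)$ and acceleration $O(\theta)$. It follows that $(x',u')$ is within $O(\theta^2)$ of the image of $(x,u)$ under the geodesic flow of $S$ for time $l$. In particular $h(u',u')=\kappa+\dot\kappa l+O(\theta^2)$. So one reflection multiplies $\theta^3/\kappa$ by $1+O(\theta^2)$.

Now follow an orbit of bounded total length with initial angle $\theta_0$. By induction its angles remain comparable to $\theta_0$, and it has $O(1/\theta_0)$ chords. Summing the errors, and using Gronwall's inequality, we see that:
\begin{enumerate}
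\item[(G1)] the orbit stays within $O(\theta_0)$ of the geodesic of $S$ with the same initial point and direction, in both position and direction;
\item[(G2)] $\delta^3\kappa$ is constant along the orbit up to a factor $1+O(\theta_0)$.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{graze}]
Let $W$ be a strongly convex ball of $S$ about $x_0$, with compact closure in $U$. For distinct $y,z\in W$, let $\kappa_y$ and $\kappa_z$ be the normal curvatures, at its two ends, of the geodesic from $y$ to $z$. Put
\[
\Lambda(y,z)=(\kappa_y/\kappa_z)^{1/3},
\]
so that $\Lambda(z,y)=\Lambda(y,z)^{-1}$.

We claim that, given $y\neq z$ and $\varepsilon>0$, there is an $\eta>0$ with the following property. If a caustic set $C$ contains a point $P$ with $\dist(P,y)<\eta$, then it contains a point $P'$ with
\begin{equation}\label{transport}
\dist(P',z)=O\big(\sqrt{s(P)}\big),\qquad s(P')\le(1+\varepsilon)\Lambda(y,z)\,s(P).
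\end{equation}
To see this, take the chord tangent at $P$ to the level set of $s$, whose projection points from the foot of $P$ toward $z$. Its maximal depth is $s(P)$, so its angle is $O(\sqrt{s(P)})$. It meets $C$, and hence so do its successors. By (G1), one of them lies within $O(\sqrt{s(P)})$ of $z$. By (G2), the maximal depth of that chord obeys the bound in \eqref{transport} if $\eta$ is small. This proves the claim. In particular, the $C_j$ accumulate at every point of $W$.

Suppose that $\Lambda(y_0,y_1)\Lambda(y_1,y_2)\Lambda(y_2,y_0)<1$ for three distinct points of $W$. Choose $\varepsilon$ so that this remains true after multiplication by $(1+\varepsilon)^3$, and choose one $\eta$ for all three sides. Start from a point of some $C_j$ very close to $y_0$, and apply the claim around the triangle. The first estimate in \eqref{transport} depends only on the depth, so errors in position do not accumulate and we may go around indefinitely. Each circuit multiplies the depth by at most a fixed factor less than one. This contradicts the lower bound on the depth of $C_j$.

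Reversing the triangle, we conclude that the product always equals one. Hence $\Lambda(y,z)=\rho(z)/\rho(y)$ for some positive function $\rho$ on $W$. It is smooth, since $\Lambda(y,\cdot)$ is smooth away from $y$. By the definition of $\Lambda$, the product $\rho^3\kappa$ is constant along geodesics.
\end{proof}

\subsection{Proof of Main Result in Rank One}\label{rankone}
Suppose that $M$ has rank one and $S$ has a Joachimsthal integral.

\begin{lemma}\label{herm}
At each $x\in S$, the map $Q$ extends uniquely to a symmetric operator on $T_xM$ whose quadratic form is Hermitian.
\end{lemma}

\begin{proof}
For $Y\in T_xS$ put
\[
\Gamma(Y)=|Y|^2\Pi_YQY-h(Y,Y)Y\in L_Y .
\]
Let $\beta'=\beta+c\ip{\cdot}{\cdot}$ and $r'(Y)=\beta'(Y,Y)/h(Y,Y)$. Substituting \eqref{jacobi} into \eqref{star} gives
\begin{equation}\label{gamma}
3c\,\ip{\Gamma(Y)}{X}=\tfrac12h(Y,Y)^2\,dr'_Y(X),\qquad X,Y\in T_xS.
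\end{equation}

We first show that $r'$ is constant. By \eqref{jacobi}, orthonormal vectors $X$ and $Y$ span a plane of curvature $c$ exactly when $X\perp L_Y$. So by \eqref{gamma}, $r'$ is constant on each plane of curvature $c$ in $T_xS$. Fix $Y$, and set
\[
W_1=L_Y\cap T_xS,\qquad W_2=L_Y^\perp\cap T_xS.
\]
Both spaces are nonzero, and any nonzero vectors of $W_1$ and $W_2$ span a plane of curvature $c$. Hence $r'$ is constant on $W_1\oplus W_2$, which has codimension at most one in $T_xS$. The form $\beta'-r'(Y)h$ vanishes on this subspace, and $\dim S\ge3$, so the form is degenerate. Thus $r'$ takes only finitely many values. Being continuous, it is constant.

Now \eqref{gamma} says that $\Gamma(Y)$ is a multiple of $N$. Since $\Gamma(Y)\in L_Y$, it vanishes unless $N\in L_Y$. By continuity it vanishes for all $Y\in T_xS$.

Extend $Q$ to a symmetric operator on $T_xM$, choosing $\ip{QN}{N}$ arbitrarily. For a $\K$-line $L$, the vanishing of $\Gamma$ says that every nonzero vector of $L\cap T_xS$ is an eigenvector of the compression of $Q$ to $L$. Therefore
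\[
\ip{QY}{Y}=k_L|Y|^2+e_L\ip{Y}{N}^2\qquad(Y\in L)
\]
for some numbers $k_L$ and $e_L$. For a symmetric operator $P$, define
\[
T_P(Y)=m\ip{PY}{Y}-|Y|^2\tr(\Pi_YP).
\]
By \eqref{jacobi}, $T_P$ is a quadratic form in $Y$. It vanishes identically exactly when the form of $P$ is Hermitian.

On $L$ we have $T_Q=e_LT_{N\otimes N}$, so $T_Q$ vanishes wherever $T_{N\otimes N}$ does. The latter form is indefinite: it equals $m-1$ at $N$ and $-1$ at unit vectors of $L_N\cap T_xS$. A quadratic form that vanishes on the null cone of an indefinite form is a multiple of it. Thus $T_Q=e\,T_{N\otimes N}$ for a constant $e$, and $Q-e\,N\otimes N$ is the required extension.

For uniqueness, note that $\ip{QN}{N}$ must equal $h(Y,Y)$ for any unit $Y\in L_N\cap T_xS$. This also shows that the extension is smooth in $x$.
\end{proof}

By (H1) there is a smooth map $F:S\to\JJ$ such that, for each $x$, the function $f=f_{F(x)}$ satisfies
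\begin{equation}\label{osc}
f=0,\qquad\nabla f=\rho N,\qquad\Hess f=\rho Q\qquad\text{at }x.
\end{equation}
We show that $F$ is constant. Fix $X\in T_xS$ and let $\dot f=f_{dF(X)}$. Differentiating the first two equations of \eqref{osc} along $X$ gives, at $x$,
\[
\dot f=-df(X)=0,\qquad \nabla\dot f=\nabla_X(\rho N)-\rho QX=0 .
\]
Next, differentiate $\Hess f(Y,Y)=\rho h(Y,Y)$, where $Y$ is tangent to $S$ and $D_XY=0$. The result is
\begin{multline*}
\Hess\dot f(Y,Y)+(\nabla_X\Hess f)(Y,Y)-2\rho\,\sigma(Y)h(X,Y)\\
=\rho\,\sigma(X)h(Y,Y)+\rho\,(D_Xh)(Y,Y).
\end{multline*}
By \eqref{dh1} this reduces to
\begin{equation}\label{third}
\Hess\dot f(Y,Y)+(\nabla_X\Hess f)(Y,Y)=-\tfrac23\rho p .
\end{equation}
On the other hand, (H2) shows that $(\nabla_Y\Hess f)(Y,Y)=0$ for all $Y\in T_xS$. Polarization and the Ricci identity give
\begin{align*}
(\nabla_X\Hess f)(Y,Y)+2(\nabla_Y\Hess f)(X,Y)&=0,\\
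(\nabla_X\Hess f)(Y,Y)-(\nabla_Y\Hess f)(X,Y)&=-\rho p.
\end{align*}
So $(\nabla_X\Hess f)(Y,Y)=-\frac23\rho p$. By \eqref{third}, $\Hess\dot f$ vanishes on $T_xS$, and (H3) gives $dF(X)=0$.

Thus $S$ lies in a Hermitian quadric. If the Joachimsthal integral exists only locally, the local quadrics agree on overlaps by the remark following (H3). This proves (2)$\Rightarrow$(3) in rank one.

\subsection{Confocal Quadrics}\label{confocal}
Suppose that $f_F$ vanishes on $S$, with the sign of $F$ chosen so that $\nabla f_F$ points outward. Write $f_\lambda=f_{F_\lambda}$. We have $\partial_\lambda F_\lambda=cF_\lambda^2$, and the upper left entry of $F^2$ is $a^2+c|b|^2$. So \eqref{jet} and homogeneity give
\[
\partial_\lambda f_\lambda=cf_\lambda^2+\tfrac14|\nabla f_\lambda|^2 .
\]
This is positive near $S$ for small $\lambda$. Hence the quadrics $f_\lambda=0$ with $\lambda\ge0$ locally foliate the inner side of $S$.

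Define a quadratic form on each tangent space of $M$ by
\[
\Delta_\lambda(w)=f_\lambda\big(\tfrac12\Hess f_\lambda(w,w)+cf_\lambda|w|^2\big)-\tfrac14df_\lambda(w)^2 .
\]

\begin{lemma}
For small $\lambda>0$, the function $\Delta_\lambda$ is constant along unit speed geodesics, and it is unchanged by reflection at $S$.
\end{lemma}

\begin{proof}
Its derivative along a geodesic is $\frac12f_\lambda(f_\lambda'''+4cf_\lambda')$, which vanishes by (H2).

For the second assertion, move the point of reflection to $o$. Then $a=0$, and $b$ is normal to $S$. Using the isotropy group, we may make $B$ diagonal and then make $b$ real. (For $\K=\mathbb O$, the group $\mathrm{Spin}(9)$ diagonalizes $B$, and its subgroup $\mathrm{Spin}(8)$ is transitive on $S^7\times S^7$; see \cite{Har}.) Now $F$ and $F_\lambda$ are real matrices, and $F_\lambda-F=c\lambda F_\lambda F$. If $a',b',B'$ are the blocks of $F_\lambda$, the first column of this identity reads
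\[
a'=\lambda\ip{b'}{b},\qquad b'-b=c\lambda B'b .
\]
By \eqref{jet}, $\Delta_\lambda(w)=ca'\ip{B'w}{w}-\ip{b'}{w}^2$. Its polarization therefore satisfies
\[
\Delta_\lambda(b,w)=\frac{a'}{\lambda}\ip{b'-b}{w}-\frac{a'}{\lambda}\ip{b'}{w}=-\frac{a'}{\lambda}\ip{b}{w}.
\]
Thus the normal vector $b$ is an eigenvector of $\Delta_\lambda$, which proves the assertion.
\end{proof}

Take a small collar $V$ at a point of $S$. Its chords are short and almost tangent to $S$. Extend each of them to a geodesic segment of a fixed small length, with the same midpoint. By strict convexity, for small $\lambda\geq0$ we have $f_\lambda''>0$ and $\frac12f_\lambda''+cf_\lambda>0$ on this segment, and $f_\lambda$ has an interior minimum at some $t_*$. Evaluating $\Delta_\lambda$ at $t_*$ shows that it has the sign of $f_\lambda(t_*)$.

If $\lambda>0$ and $f_\lambda(t_*)\le0$, then $f_0(t_*)<0$, so $t_*$ lies on the chord itself. Hence the chord meets $C_\lambda=\{f_\lambda\le0\}\cap V$ exactly when $\Delta_\lambda\le0$. It is tangent to the quadric $f_\lambda=0$ exactly when $\Delta_\lambda=0$. By the lemma, the $C_\lambda$ are caustic sets and the confocal quadrics are caustics. This proves (3)$\Rightarrow$(1) and the last assertion of Theorem \ref{main}.

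\subsection{Higher Rank Case}\label{higher}
Suppose that $M$ has rank at least two and that $S$ has a Joachimsthal integral. We derive a contradiction.

By a \emph{flat} we mean a maximal abelian subspace $\fa\subset T_xM$. We have the decomposition $T_xM=\fa\oplus\bigoplus_\alpha\fp_\alpha$ over the positive restricted roots, and we write $Z_\alpha$ for the components of a vector $Z$. For $Y\in\fa$, the operator $J_Y$ is zero on $\fa$ and equals $\epsilon\,\alpha(Y)^2$ on $\fp_\alpha$, where $\epsilon=\pm1$ depends only on $M$. Each $Z\in\fp_\alpha$ determines an element $\hat Z$ of the isotropy algebra, with
\[
\hat ZY=\alpha(Y)Z\qquad(Y\in\fa).
\]
Up to sign, $[Y,Z]=\alpha(Y)\hat Z$.

Call a pair $(x,\fa)$ \emph{adapted} if $\fa\subset T_xS$ is a flat and $N_\alpha\ne0$ for every $\alpha$.

To see that such pairs exist, identify the tangent spaces of $M$ near $x_0\in S$ with $T_{x_0}M$ by radial parallel translation. The map $x\mapsto N(x)$ then has derivative $A$ at $x_0$, so its image contains a neighborhood of $N(x_0)$ in the unit sphere. By Kostant's convexity theorem \cite{Kos}, the projection of an isotropy orbit to a flat is the convex hull of a Weyl group orbit, and so contains $0$. Hence $N(x_0)$ is orthogonal to some flat $\fa_0$. We obtain a nonempty open set $\mathcal O\subset\fa_0^\perp$ such that every vector of $\mathcal O$ is a multiple of some $N(x)$ with $(x,\fa_0)$ adapted.

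Next we describe deformations of an adapted pair. Move $x$ with velocity $X\in T_xS$, and rotate the parallel translate of $\fa$ with velocity
\[
k=\sum_\alpha\xi_\alpha\hat N_\alpha/|N_\alpha|^2,\qquad\xi_\alpha\in\R.
\]
A vector $Y$ carried along in $\fa$ has covariant derivative $kY$. The linearization of the condition $\fa\perp N$ is
\begin{equation}\label{deform}
\sum_\alpha\xi_\alpha\,\alpha(Y)=-h(X,Y)\qquad(Y\in\fa).
\end{equation}
Since the roots span $\fa^*$, the implicit function theorem applies. Thus each solution $(X,\xi)$ of \eqref{deform} is tangent to a curve of adapted pairs.

\begin{lemma}\label{flat}
For every adapted pair, $Q\fa\subset\fa$.
\end{lemma}

\begin{proof}
The left side of \eqref{star} vanishes for $X,Y\in\fa$, so $r$ is constant on $\fa$. For $Y\in\fa$, equation \eqref{star} then takes the form
\[
J_YQY=h(Y,Y)\,\ell(Y)+\psi(Y)N,
\]
with $\ell:\fa\to T_xS$ linear and $\psi$ cubic. Taking components,
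\[
\epsilon\,\alpha(Y)^2(QY)_\alpha=h(Y,Y)\,\ell(Y)_\alpha+\psi(Y)N_\alpha .
\]
A definite quadratic form in two or more variables cannot divide a nonzero product of real linear forms. So the part of $(QY)_\alpha$ orthogonal to $N_\alpha$ vanishes. We may write $(QY)_\alpha=q_\alpha(Y)N_\alpha$ with $q_\alpha\in\fa^*$, and then
\begin{equation}\label{cong}
\alpha^2q_\alpha\equiv\gamma^2q_\gamma\pmod{h|_\fa}
\end{equation}
for all roots $\alpha$ and $\gamma$. We must show that every $q_\alpha$ is zero.

First suppose that $\dim\fa\ge3$. Let $\gamma$ be a root not proportional to $\alpha$, and restrict \eqref{cong} to $\ker\gamma$. The same divisibility argument shows that $q_\alpha$ vanishes on $\ker\gamma$. There are at least two such kernels, so $q_\alpha=0$.

Now suppose that $\dim\fa=2$. Choose a complex coordinate $z$ on $\fa$ with $h(Y,Y)=|z|^2$, and write
\[
\alpha=a_\alpha z+\bar a_\alpha\bar z,\qquad q_\alpha=u_\alpha z+\bar u_\alpha\bar z .
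\]
By \eqref{cong}, the number $\tau=a_\alpha^2u_\alpha$ is independent of $\alpha$. Assume that $\tau\ne0$.

Take a deformation with $X=0$, so that $\sum\xi_\alpha a_\alpha=0$. Since $r$ is constant on each flat of the deformation, $dr_Y(kY)$ does not depend on $Y\in\fa$. Applying \eqref{star} to the vectors $kY$ and $Y$, we find that $\sum\xi_\alpha\alpha^3q_\alpha$ is a multiple of $|z|^4$. Its coefficient of $z^3\bar z$ must vanish:
\[
0=\sum_\alpha\xi_\alpha\Big(3\tau\bar a_\alpha+\bar\tau\,\frac{a_\alpha^3}{\bar a_\alpha^2}\Big)=\bar\tau\sum_\alpha\xi_\alpha\frac{a_\alpha^3}{\bar a_\alpha^2}.
\]
So every real linear relation among the $a_\alpha$ also holds among the $a_\alpha^3/\bar a_\alpha^2$. Hence $a_\alpha^3/\bar a_\alpha^2=\mu a_\alpha+\nu\bar a_\alpha$ for some constants $\mu,\nu\in\C$. That is, the unit complex numbers $w_\alpha=a_\alpha/\bar a_\alpha$ all satisfy
\[
w^3=\mu w+\nu .
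\]
Nonproportional roots give different values of $w_\alpha$. An irreducible root system of rank two has at least three root directions, and has exactly three only for $A_2$. So the root system is $A_2$, and $\sum w_\alpha=0$.

It follows that the three lines $\R a_\alpha$ meet at equal angles. With suitable signs the three $a_\alpha$ add up to zero, so they have equal modulus and $\sum a_\alpha^2=0$. Thus $h|_\fa$ is a multiple of $\sum\alpha^2$, and hence of the metric. As $\tau\ne0$ is an open condition, the same is true for all nearby adapted pairs.

Finally, take a deformation with $0\ne X\in\fa$, and carry $Y\in\fa$ along with it. Then $|Y|$ is constant, $D_XY=kY+h(X,Y)N$, and $p=0$. By \eqref{dh1}, the derivative of $h(Y,Y)$ is
\[
(D_Xh)(Y,Y)+2\ip{QY}{D_XY}=-\sigma(X)h(Y,Y)+2\sum_\alpha\xi_\alpha\,\alpha(Y)q_\alpha(Y).
\]
This must be a multiple of $|z|^2$. But the coefficient of $z^2$ in the last sum is
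\[
\tau\sum_\alpha\frac{\xi_\alpha}{a_\alpha}=\frac{\tau}{|a|^2}\,\overline{\sum_\alpha\xi_\alpha a_\alpha},
\]
where $|a|$ is the common modulus. This is nonzero by \eqref{deform}, because $h(X,X)>0$. The contradiction shows that $\tau=0$.
\end{proof}

By Lemma \ref{flat}, every adapted pair satisfies $A\fa\subset\fa$ and $\sigma|_\fa=0$. Let $Y\in\fa$, and let $X\in T_xS$ be orthogonal to $\fa$. Then $(X,0)$ solves \eqref{deform}. So there is a curve of adapted pairs in the direction $X$ along which $\fa$ is parallel to first order, for both $\nabla$ and $D$. Since $A$ preserves these flats, $(D_XA)Y\in\fa$, and hence $(D_Xh)(Y,X)=0$. Equation \eqref{dh2}, with $X$ and $Y$ exchanged, now gives
\[
\ip{J_XY}{N}=0 .
\]

Apply this to $\fa=\fa_0$. It holds for all $N\in\mathcal O$ and all $X\in\fa^\perp$ orthogonal to $N$. For $X$ in a nonempty open subset of $\fa^\perp$, the set $\mathcal O\cap X^\perp$ is nonempty, and so it spans $\fa^\perp\cap X^\perp$. Since $J_XY\perp X$, we get $J_XY\in\fa$ for these $X$. This is a polynomial condition, so it holds for all $X\in\fa^\perp$.

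By irreducibility, there are roots $\alpha$ and $\gamma$ that are neither proportional nor orthogonal. Choose $Y\in\fa$ with $\gamma(Y)=0\neq\alpha(Y)$, and let $0\ne Z\in\fp_\alpha$ and $Z'\in\fp_\gamma$. Then
\[
J_{Z+Z'}Y-J_ZY=\pm\,\alpha(Y)\,\hat ZZ'
\]
lies in $\fa$. It is also orthogonal to $\fa$, because $\hat Z$ is skew and maps $\fa$ into $\fp_\alpha$. So $\hat Z$ annihilates $\fp_\gamma$.

However, for a suitable $t$ the isometry $\exp(t\hat Z)$ induces the reflection $s_\alpha$ on $\fa$. It therefore carries $\fp_\gamma$ to the root space of $s_\alpha\gamma\ne\pm\gamma$. This contradiction completes the proof of Theorem \ref{main}.

\subsection{Closed Tables}\label{closed}
\begin{proof}[Proof of Theorem \ref{tables}]
Let $\partial K$ be a convex caustic. The billiard map is a homeomorphism of the space of oriented chords of $\Omega$, and it preserves the set $\mathcal T$ of chords tangent to $\partial K$. Let $\mathcal M$ be the set of chords meeting the interior of $K$. It is open and disjoint from $\mathcal T$, and $\mathcal M\cup\mathcal T$ is closed. It is also connected, being a continuous image of the unit tangent bundle of the interior of $K$. So $\mathcal M$ is a component of the complement of $\mathcal T$.

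A shortest segment from an interior point of $K$ to $S=\partial\Omega$ is normal to $S$, so its chord reflects onto itself. Hence the billiard map preserves $\mathcal M$. It follows that $K$ meets any collar of $S$ in a caustic set.

If (2) fails, we obtain caustic sets, in a collar of all of $S$, that accumulate at some point of $S$. The set of such points is closed, and it is open by Proposition \ref{graze}. So it is all of $S$. By Theorem \ref{main}, $M$ has rank one and $S$ lies in a Hermitian quadric.

By \S\ref{confocal} and compactness, strictly convex confocal quadrics foliate an inner neighborhood of $S$, and their tangent chords reflect to tangent chords. By strict convexity of the leaves, the leaf parameter has no interior local minimum along a chord. So each chord meets the region inside a leaf in a connected set. This gives (1), which clearly excludes (2).
\end{proof}

\section{Afterword}
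The separate treatment of the root system $A_2$ in Lemma \ref{flat} reflects a real example. Regard $SL(3,\R)/SO(3)$ as the space of positive definite symmetric matrices $P$ of determinant one. Let $f(P)=\tr(FP)$, where $F$ is symmetric, nonsingular and indefinite. By the Cayley--Hamilton theorem, along each geodesic $f'''$ is a linear combination of $f'$ and $f$. So $\nabla^3f(Y,Y,Y)=0$ for $Y$ tangent to the hypersurface $f=0$, and this is equivalent to \eqref{joach} with $\rho=|\nabla f|$. Thus Joachimsthal integrals do occur in higher rank, and the convexity hypothesis in Theorem \ref{main} cannot be dropped.

Two questions are left open. In constant curvature, a single caustic already forces the boundary to be a quadric \cite{Ber,Glu}. Our argument needs caustics arbitrarily near the boundary, and we do not know whether one suffices in the spaces considered here. We have also not treated reducible symmetric spaces. Proposition \ref{graze} and Lemma \ref{key} hold there with the same proofs, but the solutions of \eqref{star} remain to be classified.

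\begin{thebibliography}{99}
\bibitem{Ber} M. Berger, \emph{Seules les quadriques admettent des caustiques}, Bull. Soc. Math. France 123 (1995), 107--116.
\bibitem{Fie} C. Fierobe, \emph{Only quadrics have pseudo-caustics -- on caustics of Riemannian, pseudo-Euclidean and projective billiards in higher dimensions}, arXiv:2306.06757.
\bibitem{Glu} A. Glutsyuk, \emph{On commuting billiards in higher-dimensional spaces of constant curvature}, Pacific J. Math. 305 (2020), 577--595.
\bibitem{GIT} A. Glutsyuk, I. Izmestiev and S. Tabachnikov, \emph{Four equivalent properties of integrable billiards}, Israel J. Math. 241 (2021), 693--719.
\bibitem{Gru} P. M. Gruber, \emph{Only ellipsoids have caustics}, Math. Ann. 303 (1995), 185--194.
\bibitem{Har} F. R. Harvey, \emph{Spinors and Calibrations}, Academic Press, 1990.
\bibitem{Hel} S. Helgason, \emph{Differential Geometry, Lie Groups, and Symmetric Spaces}, Academic Press, 1978.
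\bibitem{Kos} B. Kostant, \emph{On convexity, the Weyl group and the Iwasawa decomposition}, Ann. Sci. \'Ecole Norm. Sup. (4) 6 (1973), 413--455.
\bibitem{Laz} V. F. Lazutkin, \emph{The existence of caustics for a billiard problem in a convex domain}, Math. USSR Izv. 7 (1973), 185--214.
\bibitem{Mos} G. D. Mostow, \emph{Strong Rigidity of Locally Symmetric Spaces}, Ann. of Math. Studies 78, Princeton University Press, 1973.
\bibitem{NR} R. Niebergall and P. J. Ryan, \emph{Real hypersurfaces in complex space forms}, in Tight and Taut Submanifolds, MSRI Publ. 32, Cambridge University Press, 1997, 233--305.
\bibitem{NS} K. Nomizu and T. Sasaki, \emph{Affine Differential Geometry}, Cambridge University Press, 1994.
\bibitem{OAI} OpenAI, \emph{Rigidity of smooth billiards with a continuous caustic collar}, preprint, 2026, github.com/openai/math.
\bibitem{Por} H. Poritsky, \emph{The billiard ball problem on a table with a convex boundary---an illustrative dynamical problem}, Ann. of Math. 51 (1950), 446--470.
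\bibitem{Tai} S.-S. Tai, \emph{Minimum imbeddings of compact symmetric spaces of rank one}, J. Differential Geom. 2 (1968), 55--66.
\bibitem{Ves} A. P. Veselov, \emph{Confocal surfaces and integrable billiards on the sphere and in the Lobachevsky space}, J. Geom. Phys. 7 (1990), 81--107.
\end{thebibliography}

\end{document}
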